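# Almost-Optimal Sublinear-Time Edit Distance at Every Distance

Claude

*Autonomous unpublished manuscript*

## Abstract

The $(k,K)$-gap edit distance problem asks whether two length-$n$ strings are within edit distance $k$ or farther apart than $K$. For the subpolynomial gap $K=k^{1+o(1)}$, the fastest known sublinear algorithm [Bringmann, Cassis, Fischer, and Kociumaka; SODA '24] takes time $O(n/k+k^{2+o(1)})$. It meets the known lower bound of roughly $n/k+\sqrt n$ only for $k\le n^{1/3}$, and it stops being sublinear at $k=\sqrt n$.

We solve the $(k,k^{1+o(1)})$-gap problem in time $O(n/k+\sqrt n)$, answering an open question of these authors. More generally, whenever $K/k$ exceeds a certain subpolynomial function of $n$, we solve the $(k,K)$-gap problem in time $(n/K+\sqrt{nk/K})\cdot n^{o(1)}$. We also prove that $\Omega(n/K+\sqrt{nk/K})$ queries are necessary. This determines the time and query complexity of the problem for all $k$ and $K$, up to subpolynomial factors in the gap and in the running time.

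## 1 Introduction

The *edit distance* $\mathrm{ED}(X,Y)$ counts the fewest insertions, deletions and substitutions that turn a string $X$ into a string $Y$. It is a standard way to compare documents and biological sequences. Dynamic programming computes it in quadratic time, which is essentially optimal under the Strong Exponential Time Hypothesis [BI18]. When the distance is $k$, the Landau–Vishkin algorithm needs only $O(n+k^2)$ time [LV88].

This paper concerns algorithms that estimate the distance without reading all of the input. We show that a subpolynomial approximation takes time $\widehat O(n/k+\sqrt n)$, and that this is the right bound for every $k$. Here $\widehat O$ and $\widehat\Omega$ hide factors $n^{o(1)}$, and $\widetilde O$ hides polylogarithmic factors.

### 1.1 Previous Work

In close-to-linear time, edit distance can be approximated within subpolynomial [AO12], polylogarithmic [AKO10] and constant factors [AN20]. A $(1+\varepsilon)$-approximation is known in slightly subquadratic time [MR26], and a recent preprint claims one in almost-linear time [OAI26]. None of these running times is sublinear.

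Sublinear algorithms are stated for the *$(k,K)$-gap* problem of telling $\mathrm{ED}(X,Y)\le k$ from $\mathrm{ED}(X,Y)>K$. Table 1 lists the known bounds.

**Table 1.** Randomized algorithms for $(k,K)$-gap edit distance.

| Source | Running time | Assumptions |
|---|---|---|
| Batu et al. [BEK+03] | $\widetilde O(k^2/n+\sqrt k)$ | $K=\Omega(n)$, $k\le n^{1-\Omega(1)}$ |
| Andoni, Onak [AO12] | $\widehat O(n^2k/K^2)$ | $K\ge k^{1+\Omega(1)}$ |
| Goldenberg, Krauthgamer, Saha [GKS19] | $\widetilde O(nk/K+k^3)$ | $K\ge k^{1+\Omega(1)}$ |
| Kociumaka, Saha [KS20] | $\widetilde O((nk+\sqrt{nk^5})/K+k^2)$ | $K\ge k^{1+\Omega(1)}$ |
| Goldenberg et al. [GKKS22] | $\widetilde O(n\sqrt k/K+nk^2/K^2)$ | $K\ge k^{1+\Omega(1)}$ |
| Bringmann et al. [BCFN22a] | $\widehat O(n/k+k^4)$ | $K=k^{1+o(1)}$ |
| Bringmann et al. [BCFK24] | $\widehat O(n/k+k^2)$ | $K=k^{1+o(1)}$ |
| Bringmann et al. [BCFK24] | $\widehat O(n/K+\sqrt{nk}+k^2)$ | $K\ge k^{1+\Omega(1)}$ |
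| *This work (Corollary 2)* | $O(n/k+\sqrt n)$ | $K=k^{1+o(1)}$ |
| *This work (Corollary 3)* | $\widehat O(n/K+\sqrt{nk/K})$ | $K\ge k^{1+\Omega(1)}$ |

The closest work is that of Bringmann, Cassis, Fischer and Kociumaka [BCFK24]. For any $2\le\Delta\le n$, their main theorem gives time $O(n/K+kK)\cdot\Delta^3(\log n)^{O(\log_\Delta n)}$, provided that $K/k\ge(\log n)^{c\log_\Delta n}$ for a large constant $c$.

For $k\ge\sqrt n$, no truly sublinear time bound was known for a subpolynomial gap. Goldenberg, Kociumaka, Krauthgamer and Saha [GKKS22] showed that $\widehat O(n/\sqrt k)$ *queries* suffice for such a gap, which is optimal among non-adaptive algorithms. Their running time, however, remains almost linear.

The best general lower bound for a subpolynomial gap is $\widehat\Omega(n/k+\sqrt n)$ [BEK+03, AN10]. Andoni and Nguyen [AN10] attain it for strings without repeated characters. For arbitrary strings, even time $\widehat O(n/k+k)$ was known only after preprocessing one string in almost-linear time [BCFN22b]. This led to the first open problem of [BCFK24]:

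> *Question: Does time $\widehat O(n/k+\sqrt n)$ suffice for $(k,k^{1+o(1)})$-gap edit distance?*

### 1.2 Our Results

The answer is yes. Throughout, let
$$\gamma(n)=2^{(\log n)^{3/4}(\log\log n)^{1/4}}=n^{o(1)}.$$

**Theorem 1 (Main Theorem).** *There are a constant $c$ and a randomized algorithm with the following guarantee. For $1\le k\le K<n$ with $K/k\ge\gamma(n)^c$, it solves the $(k,K)$-gap edit distance problem with probability at least $2/3$ in time*
$$O\Big(\frac nK+\sqrt{\frac{nk}{K}}\Big)\cdot\gamma(n)^c.$$

**Corollary 2 (Subpolynomial Gap).** *For $k\ge4$, the $(k,\,k\cdot\gamma(k)^{O(1)})$-gap edit distance problem can be solved in time $O(n/k+\sqrt n)$.*

This is a polynomial improvement for every $k\ge n^{1/3+\Omega(1)}$, and it is truly sublinear for every $k\ge n^{\Omega(1)}$. At $k=\sqrt n$, the running time drops from about $n$ to $\sqrt n$.

**Corollary 3 (Polynomial Gap).** *If $K\ge k^{1+\varepsilon}$ for a constant $\varepsilon>0$, then the $(k,K)$-gap edit distance problem can be solved in time $(n/K+\sqrt{nk/K})\cdot n^{o(1)}$.*

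A simple extension of the arguments in [BEK+03, AN10] shows that these bounds are almost optimal.

**Theorem 4 (Lower Bound).** *Let $1\le k\le K<n$. Over an alphabet of size $100n^2$, every algorithm that solves the $(k,K)$-gap edit distance problem with probability at least $2/3$ makes $\Omega(n/K+\sqrt{nk/K})$ queries in the worst case.*

Our subpolynomial factors are larger than those of [BCFK24]. Their algorithm handles the gap $2^{\Theta(\sqrt{\log k\log\log k})}$, and polylogarithmic gaps at an extra cost of $k^\varepsilon$. Theorem 1 does not cover such small gaps.

### 1.3 Technical Overview

We start from the recursion of Andoni, Krauthgamer and Onak [AKO10]. To certify that a window of $X$ is close to $Y$ at a shift $x$, split it into about $b$ subwindows and give each a random error *tolerance*. It then suffices that each subwindow matches, within its tolerance, at some shift near $x$. Windows shorter than their tolerance need no work, and only $\widehat O(n/K)$ windows remain. The difficulty is to find their shifts.

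**Improvement 1: Few Candidate Shifts.** A recursive call receives a window, an interval of shifts, a tolerance and an error *budget* $e$. It either certifies a match within the tolerance, or it returns a *witness* that no shift in the interval matches within the budget. A witness is a small tree of subwindows, each with its own budget.

The call tries one candidate shift at a time. If the candidate fails, the subwindows that caused the failure return witnesses. We evaluate these on the whole interval and take a surviving shift as the next candidate.

Only $O(\log n)$ candidates are ever tried. The reason is that a window which approximately occurs at nearby shifts $s_1,s_2,s_3$ also does so, apart from its ends, at $s_1-s_2+s_3$. The surviving shifts inherit this closure property. Among $O(\log n)$ integers of polynomial size, two subsets have the same sum. So with too many candidates, a failed candidate would be an alternating sum of later survivors, contradicting closure.

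Closure needs windows that are longer than the interval of shifts, whereas the recursive calls return witnesses with much shorter windows. We therefore construct witnesses that stay correct when their lower levels are cut off. Each call cuts at length about $e$, so evaluating a witness reduces to pattern matching on strings of length $\widehat O(e)$.

Excluding many shifts with a small certificate is in the spirit of Vishkin's deterministic sampling for exact matching [Vis91]. The counting step is the standard bound on dissociated sets [TV06]. We distribute the budgets by a doubling search, as in [BCFK24].

**Improvement 2: Sublinear Pattern Matching.** With linear-time pattern matching, this scheme would cost $\widehat O(n/K+k)$. To go further, we show how to find all approximate occurrences with about $E$ edits in a text of length $m$ in time $\widehat O(m/\sqrt E)$.

The square root comes from birthday sampling, as in [BEK+03, AN10, GKKS22]. Comparing all pairs of sampled windows would lose this gain in the running time. Instead, we cluster the windows level by level. Like Andoni and Onak [AO12], we pass through a sparse graph and Bourgain's embedding [Bou85] at each level. We then combine the subwindows using Indyk's separators for $\ell_\infty$ [Ind01].

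### 1.4 Open Questions

1. Can a polylogarithmic gap be achieved in time $(n/k+\sqrt n)\cdot n^{\varepsilon}$?
2. Can a constant gap be achieved in time $\widehat O(n/k+\mathrm{poly}(k))$? This is the second question of [BCFK24], and we do not resolve it.

### 1.5 Outline

Section 2 collects basic tools. Section 3 proves Theorem 1 and its corollaries, using a pattern matching lemma that is proved in Section 4. Section 5 proves the lower bound.

## 2 Preliminaries

The inputs $X,Y$ have length $n$, which we assume to be sufficiently large. An algorithm must answer Close if $\mathrm{ED}(X,Y)\le k$ and Far if $\mathrm{ED}(X,Y)>K$. We use the word RAM with constant-time access to characters. Logarithms are binary, and $\gamma=\gamma(n)$.

Fix an odd integer $t=\Theta(\log n)$ with a sufficiently large constant. *With high probability* (w.h.p.) means with probability $1-2^{-\Omega(t)}$. All our union bounds range over $n^{O(1)}$ events, with an exponent independent of the constant in $t$.

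**Windows.** Edit distance is subadditive under concatenation. It is also *hereditary*: restricting two strings of equal length to the same interval of positions does not increase their distance [GKKS22, Facts 2.1 and 2.2].

We place all strings under consideration inside one string $S:\mathbb Z\to\Sigma$ with period $n^{O(1)}$. For real $r\ge0$, the *window of radius $r$ at $p$* consists of the characters $S[p+y]$ for the integers $-r\le y<r$. Let $D_r(p,q)$ be the edit distance between the windows of radius $r$ at $p$ and at $q$.

**Lemma 5 (Windows).** *Let $b\ge2$ and $\ell'\ge1$ be integers and $\ell=b\ell'$. For $-b\le j\le b$, write $p_j=p+j\ell'$ and $q_j=q+j\ell'$.*

*(a) $D_r$ is a pseudometric, $D_r(p,q)\le2|p-q|$, and $D_r(p,q)\le 2r$ for integer $r$.*

*(b) If $|o|+r'\le r$, then $D_{r'}(p+o,q+o)\le D_r(p,q)$.*

*(c) For $r\ge\ell'/2$ and any integers $s_j$, we have $D_\ell(p,q)\le\sum_j\big(D_r(p_j,q_j+s_j)+2|s_j|\big)$.*

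*(d) If $\rho\in[2,3]$ and $D_{\rho\ell}(p,q)\le E$, then there are integers $s_j$ with $|s_j|\le E$ such that the numbers $c_j=D_{\rho\ell'}(p_j,q_j+s_j)$ satisfy $c_j\le E$ and $\sum_jc_j\le12E$.*

*Proof.* Part (a) is immediate, and (b) is heredity. For (c), the windows of radius $\ell'/2$ at the $p_j$ tile a window containing the one of radius $\ell$ at $p$. Hence $D_\ell(p,q)\le\sum_jD_r(p_j,q_j)$, and (a) finishes the argument.

For (d), fix an optimal alignment and charge each edit to the position of the first window where it occurs. Insertions are charged to an adjacent position. The window of radius $\rho\ell'$ at $p_j$ lies inside the first window, because $b+\rho\le\rho b$. Let $z_j$ be its total charge. Each position lies in at most six such windows, so $\sum_jz_j\le6E$.

The $j$-th window is aligned at cost at most $z_j$ with a fragment whose start is displaced by some $s_j$ with $|s_j|\le E$. Correcting the length of this fragment costs at most $z_j$ more, so $c_j\le2z_j$. If $2z_j>E$, use $s_j=0$ instead, which gives $c_j\le E$ by (b). ∎

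**Lemma 6 (Chains).** *Let $v_0,\dots,v_m$ be integers, and let each step $v_{i-1}\to v_i$ be declared a jump or a slide. Suppose that the values $D_r(v_{i-1},v_i)$ of the jumps sum to at most $E$, and that the lengths $|v_i-v_{i-1}|$ of the slides sum to at most $\delta\le r$. Let $\sigma$ be the sum of $v_i-v_{i-1}$ over the slides. Then $D_{r-\delta}(v_0,v_m-\sigma)\le E$.*

*Proof.* Let $\sigma_i$ be the contribution of the first $i$ steps to $\sigma$, and consider the sequence $v_i-\sigma_i$. A slide leaves it unchanged. A jump has both endpoints translated by the same amount, of absolute value at most $\delta$. Apply Lemma 5(b) and the triangle inequality. ∎

**Precision Sampling.** We use a threshold form of precision sampling [AKO10, And17]. Let $b\ge2$ be a power of two and let $\Gamma\ge1$. The distribution $\mathcal D(b,\Gamma)$ is supported on the powers of two in $[1/b,1]$. It is defined by $\Pr[U\le v]=v/\Gamma$ for each such $v<1$. For every $v$ in the support we have $v/(2\Gamma)\le\Pr[U=v]\le v$. In particular, $\mathbb E[1/U]\le1+\log b$.

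**Lemma 7 (Precision Sampling).** *Fix $a_{-b},\dots,a_b\ge0$, and draw $U_{-b},\dots,U_b$ independently from $\mathcal D(b,\Gamma)$. Let $\mathcal E$ be the event that $a_j\le U_j$ for all $j$.*

*(a) If all $a_j\le1$, then $\Pr[\mathcal E]\ge1-\sum_ja_j/\Gamma$.*

*(b) If $\sum_ja_j\ge2\Gamma t+3$, then $\Pr[\mathcal E]\le\exp(-t)$.*

*Proof.* For $a_j\le1$ we have $\Pr[U_j<a_j]\le a_j/\Gamma$, which gives (a). In (b) we may assume that all $a_j\le1$. The terms with $a_j\le1/b$ sum to at most $3$. Every other term satisfies $\Pr[a_j\le U_j]\le1-a_j/(2\Gamma)$. Multiply these bounds. ∎

## 3 Almost-Optimal Algorithm

This section proves Theorem 1. The algorithm accesses the strings only through the following subroutine, which we construct in Section 4.

**Lemma 8 (Pattern Matching).** *There are an integer $g=2^{O(\sqrt{\log n\log\log n})}$ and an algorithm with the following guarantee. Given strings $P,T$ with $1\le|P|\le|T|\le n^2$ and a threshold $E>0$, it outputs a set $A\subseteq\{0,\dots,|T|-|P|\}$ as a list of intervals. W.h.p., every $i$ in this range satisfies*
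$$\mathrm{ED}(P,T[i..i+|P|))\le E\ \Longrightarrow\ i\in A\ \Longrightarrow\ \mathrm{ED}(P,T[i..i+|P|))\le gE.$$
*The expected running time is $g^{O(1)}(1+|T|/\sqrt E)$.*

We fix the parameters
$$b=2^{\lceil\log\gamma\rceil},\qquad h=\lceil\log_bn\rceil,\qquad \ell_d=b^d,\qquad w=\max\{1,kK/n\},$$
$$\Lambda=gt,\qquad Q=t^{h+1}+1,\qquad\Gamma=24tQ,$$
$$M=4h^2tb\Lambda^h,\qquad G_d=6bg\Lambda^h(3\Gamma t)^d.$$
Since $h=O((\log n/\log\log n)^{1/4})$, each of $b$, $\Lambda^h$, $\Gamma^h$, $M$ and $G_h$ is at most $\gamma^{O(1)}$.

Let $z=4\ell_h$, and let $S$ be the periodic extension of $X\#^{z-n}Y\#^{z-n}$, where $\#$ is a padding symbol. By heredity and subadditivity,
$$D_{\ell_h}(0,z)=D_{3\ell_h}(0,z)=\mathrm{ED}(X,Y).\tag{1}$$

### 3.1 Witnesses and their Properties

A witness is a system of constraints on a shift. We read it at a *slack* $i\in\{0,\dots,h\}$, and a larger slack makes the constraints weaker. For $Z\subseteq\mathbb Z$, let $\mathrm{dist}(s,Z)=\min_{s'\in Z}|s-s'|$, which is infinite if $Z$ is empty.

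**Definition 9 (Witness).** A *witness* is a rooted tree in which each node has a label $(p,d,e)$, consisting of a position $p$, a level $d\in\{0,\dots,h\}$ and a budget $e>0$. The children of such a node have labels $(p+j\ell_{d-1},d-1,e')$ with $|j|\le b$ and $e'\le e$. Labels may repeat. For a node $u$ with label $(p,d,e)$, let
$$L_i(u)=\{s\in\mathbb Z: D_{(3-i/h)\ell_d}(p,p+s)\le\Lambda^ie\}.$$
If $u$ is a leaf, let $Z_i(u)=L_i(u)$. Otherwise let
$$Z_i(u)=\{s:\ \mathrm{dist}(s,Z_i(u'))>\Lambda^ie\text{ for at most }t^{i+1}\text{ children }u'\text{ of }u\}.\tag{2}$$
The sets $Z_i^+(u)$ are defined in the same way, except that the threshold at the leaves is $g\Lambda^ie$. For a witness $W$, we write $Z_i(W)$ and $Z^+_i(W)$ for the sets at its root.

A witness is *valid* if, for every inner node $u$ with budget $e$, every slack $i$ and every $s\in L_i(u)$, at most $t$ children $u'$ satisfy $\mathrm{dist}(s,L_i(u'))>\Lambda^ie$.

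To *truncate* a witness at a level $d'$, not above the level of its root, is to delete all nodes of level below $d'$.

**Lemma 10 (Truncation).** *In a valid witness $W$, every node satisfies $L_i(u)\subseteq Z_i(u)$. Every truncation $W'$ of $W$ is valid and satisfies $Z_i(W')\subseteq Z_i(W)$.*

*Proof.* Rule (2) is monotone in the sets of the children. The first claim therefore follows from validity by induction from the leaves. Truncation replaces $Z_i(u)$ by its subset $L_i(u)$ at the new leaves, so the set at the root can only shrink. Each remaining inner node keeps all its children, so $W'$ is valid. ∎

If the windows at the leaves are long enough, alternating sums cost only one unit of slack.

**Lemma 11 (Closure).** *Let $W$ be a witness with root budget $e$ whose leaves all have level $d'$, where $\ell_{d'}\ge Me$. Let $I$ be an interval of diameter at most $2b\Lambda^he$, and let $i<h$. If $s_1,\dots,s_t\in Z_i^+(W)\cap I$, then*
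$$s_1-s_2+s_3-\dots+s_t\in Z_{i+1}(W).$$

*Proof.* We prove the following by induction from the leaves. If $u$ has depth $f$, and $s_1,\dots,s_t\in Z_i^+(u)$ have diameter at most $2(b+f)\Lambda^he$, then their alternating sum $s$ lies in $Z_{i+1}(u)$. Let $p$ and $e_u\le e$ be the position and budget of $u$.

Suppose that $u$ is a leaf. Consider the chain
$$p\to p+s_1\leadsto p+s_2\to p\to p+s_3\leadsto p+s_4\to p\to\cdots\to p+s_t,$$
where $\to$ is a jump and $\leadsto$ is a slide. There are $t$ jumps, each of cost at most $g\Lambda^ie_u$ at radius $(3-i/h)\ell_{d'}$. The slides have total length at most
$$2t(b+h)\Lambda^he\le Me/h\le\ell_{d'}/h.$$
Lemma 6 gives $D_{(3-(i+1)/h)\ell_{d'}}(p,p+s)\le\Lambda^{i+1}e_u$, as required.

Suppose that $u$ is an inner node. For all but at most $t\cdot t^{i+1}$ children $u'$, there are $y_1,\dots,y_t\in Z_i^+(u')$ with $|y_a-s_a|\le\Lambda^ie_u$ for every $a$. These numbers have diameter at most $2(b+f+1)\Lambda^he$. By induction, their alternating sum lies in $Z_{i+1}(u')$. It differs from $s$ by at most $t\Lambda^ie_u\le\Lambda^{i+1}e_u$. Hence $s\in Z_{i+1}(u)$. ∎

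**Lemma 12 (Evaluation).** *Let $W$ be a witness with $\gamma^{O(1)}$ nodes and root budget $e$. Suppose that its leaves all have level $d'$, where $\ell_{d'}\ge e$, and have budgets at least $e'$. Let $I$ be an interval of diameter at most $2b\Lambda^he$. An algorithm $\mathrm{Eval}(W,i,I)$ computes a set $C$, as a list of intervals, such that w.h.p.*
$$Z_i(W)\cap I\subseteq C\subseteq Z_i^+(W)\cap I.$$
*Its expected running time is $\gamma^{O(1)}(1+\ell_{d'}/\sqrt{e'})$.*

*Proof.* At each leaf $u$, apply Lemma 8 with the window and threshold from the definition of $L_i(u)$. The text covers all shifts within distance $h\Lambda^he$ of $I$, so its length is at most $\gamma^{O(1)}\ell_{d'}$. Combine the resulting sets bottom-up by rule (2), and intersect the set at the root with $I$.

The second inclusion follows from monotonicity. For the first, induction shows that the set computed at a node $u$ of depth $f$ contains all elements of $Z_i(u)$ within distance $f\Lambda^he$ of $I$.

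To apply (2), we widen and merge the intervals of each child and then sweep over all endpoints. The result has at most one more interval than the children have together. Hence the calls to Lemma 8 dominate the running time, up to a factor $\gamma^{O(1)}$. ∎

### 3.2 Algorithm

The procedure $\mathrm{Test}(p,d,I,e,\tau)$ receives a position $p$, a level $d$, a nonempty interval $I$ of integer shifts, a budget $e$ and a tolerance $\tau$. They satisfy
$$0<\min\{w,\tau\}\le e\le\tau,\qquad e\le k,\qquad\operatorname{diam}(I)\le2b\Lambda^he.\tag{3}$$
The procedure returns Close or a witness with root label $(p,d,e)$.

**Algorithm 1.**

```
Test(p, d, I, e, τ)
 1  if 2ℓ_d ≤ G_d·τ: return Close
 2  W ← a single node with label (p, d, e);   i ← h − d
 3  d* ← the least integer d' ≥ 0 with ℓ_{d'} ≥ M·e
 4  if d ≤ d*: return W if Eval(W, i, I) = ∅, and Close otherwise
 5  C ← I
 6  repeat t times:                                    (rounds)
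 7      pick any x ∈ C;   J ← {s ∈ ℤ : |s − x| ≤ Λ^h·e}
 8      repeat Q times:
 9          if Trial(p, d, J, e, τ) returns Close: return Close
10          truncate the returned witness at level d*
            and attach it below the root of W
11      C ← Eval(W, i, I)
12      if C = ∅: return W
13  abort the whole algorithm

Trial(p, d, J, e, τ)
14  draw U_j, V_j (−b ≤ j ≤ b) independently from D(b, Γ)
15  for j = −b, …, b:
16      for v = 1/b, 2/b, 4/b, …, V_j:
17          e' ← min{τ·U_j, max{w, v·e}}
18          call Test(p + j·ℓ_{d−1}, d − 1, J, e', τ·U_j)
19          if it returns Close: continue with the next j
20          if v = V_j: return the witness it returned
21  return Close
```

**Invariants.** Condition (3) is preserved. Indeed, the budget in Line 17 satisfies $e/b\le e'\le e$ and $\min\{w,\tau U_j\}\le e'\le\tau U_j$. Thus $\operatorname{diam}(J)\le2\Lambda^he\le2b\Lambda^he'$.

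Whenever $W$ is evaluated or returned, all its leaves have level $d'=\min\{d,d^*\}$. This follows by induction, because $e'\le e$ implies that a recursive call has no larger value of $d^*$. Moreover $\ell_{d'}\ge e$, since $\ell_{d^*}\ge Me$ and, past Line 1, $\ell_d\ge\tau\ge e$. Every node has at most $tQ$ children, so $W$ has $\gamma^{O(1)}$ nodes. Hence Lemma 12 applies in Lines 4 and 11.

Finally, each call makes at most $3btQ(1+\log b)$ recursive calls, so there are at most $n^{1+o(1)}$ calls in total.

**Correctness.** We show that both kinds of output are reliable.

**Lemma 13 (Correctness).** *W.h.p., no call aborts and every call satisfies the following.*

*(i) If it returns Close, then $D_{\ell_d}(p,p+s)\le G_d\tau$ for some $s\in I$.*

*(ii) If it returns a witness $W$, then $W$ is valid and $Z_{h-d}(W)\cap I=\emptyset$.*

*Proof.* Write $p_j=p+j\ell_{d-1}$. We first exclude three kinds of bad events.

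*Event 1:* Some call to Eval errs.

*Event 2:* In some trial, the numbers
$$a_j=\frac{\min_{s\in J}D_{\ell_{d-1}}(p_j,p_j+s)}{G_{d-1}\tau}$$
satisfy $a_j\le U_j$ for all $j$, although $\sum_ja_j\ge2\Gamma t+3$. These numbers are determined before the trial starts. By Lemma 7(b), this has probability at most $\exp(-t)$ per trial.

*Event 3:* Consider a call with root node $u$, a slack $i'$ and a shift $s\in L_{i'}(u)$. Fix numbers $s_j,c_j$ by Lemma 5(d), with $q=p+s$, $\rho=3-i'/h$ and $E=\Lambda^{i'}e$. Call a trial *unlucky* for $(i',s)$ if $c_j>E\min\{U_j,V_j\}$ for some $j$. The bad event is that more than $t$ trials of this call are unlucky.

By Lemma 7(a), each trial is unlucky with probability at most $24/\Gamma=1/(tQ)$, independently of the others. So Event 3 has probability at most $\binom{tQ}{t}(tQ)^{-t}\le1/t!$ for this call and this pair $(i',s)$. As $S$ is periodic, only $n^{O(1)}$ pairs need to be considered.

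By a union bound, w.h.p. no bad event occurs. We assume this and argue by induction on $d$.

*Base cases.* Line 1 is correct by Lemma 5(a). In Line 4, a nonempty result contains a shift $s\in I$ with $D_{\ell_d}(p,p+s)\le g\Lambda^he\le G_d\tau$. An empty result gives (ii), since a single node is valid. From now on $d>d^*$, so $i=h-d<h$.

*Property (i).* If a trial returns Close, then induction gives $a_j\le U_j$ for all $j$. Hence $\sum_ja_j<2\Gamma t+3$. Lemma 5(c) yields
$$D_{\ell_d}(p,p+x)\le(2\Gamma t+3)G_{d-1}\tau+6b\Lambda^he\le G_d\tau.$$

*Property (ii).* Line 12 returns $W$ only if $Z_i(W)\cap I=\emptyset$. The subtrees attached in Line 10 are valid by induction and Lemma 10. It remains to check validity at the root $u$.

Let $s\in L_{i'}(u)$, and let $u'$ be a child produced at index $j$ by a trial that is not unlucky for $(i',s)$. Its budget is
$$e'=\min\{\tau U_j,\max\{w,V_je\}\}\ge e\min\{U_j,V_j\}.$$
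So $c_j\le\Lambda^{i'}e'$, which means that $s+s_j\in L_{i'}(u')$. Also $|s_j|\le\Lambda^{i'}e$. Each trial produces at most one child, and at most $t$ trials are unlucky. Thus $W$ is valid.

*No abort.* Let $m=(t-1)/2$, and suppose that the call picks candidates $x_1,\dots,x_{m+1}$. Let $W_r$ be the witness after round $r$.

Each subtree $W'$ attached in round $r$ satisfies $Z_{i+1}(W')\cap J=\emptyset$, by induction and Lemma 10. Hence $\mathrm{dist}(x_r,Z_{i+1}(W'))>\Lambda^{i+1}e$. There are $Q>t^{i+2}$ such subtrees, so
$$x_r\notin Z_{i+1}(W_r)\qquad\text{for all }r\le m.\tag{4}$$
On the other hand, attaching further children can only shrink $Z_i^+(W)$. Therefore
$$x_{r'}\in Z_i^+(W_r)\cap I\qquad\text{for all }r'>r.\tag{5}$$

The subset sums of the $m$ numbers $x_r-x_{m+1}$ take at most $2m\operatorname{diam}(I)+1\le2mn^2+1<2^m$ values. So two distinct subsets have equal sums. This gives coefficients $\epsilon_r\in\{-1,0,1\}$, not all zero, with $\sum_r\epsilon_r(x_r-x_{m+1})=0$. Let $r$ be the first index with $\epsilon_r\ne0$. We may assume that $\epsilon_r=-1$, and then
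$$x_r=x_{m+1}+\sum_{r<r'\le m}\epsilon_{r'}(x_{r'}-x_{m+1}).$$
After padding with terms $x_{m+1}-x_{m+1}$, the right-hand side is an alternating sum of $t$ candidates from rounds after $r$. By (5) and Lemma 11, $x_r\in Z_{i+1}(W_r)$. This contradicts (4), so the call returns within $m$ rounds. ∎

**Running Time Analysis.** Define the *potential* of a call as $0$ if it returns in Line 1, and otherwise as
$$\Phi=\frac{\sqrt w\,\ell_d}{\tau}+\frac e{\sqrt w}.$$
In the latter case $\ell_d\ge\tau$, so $\Phi\ge1$.

**Lemma 14 (Running Time).** *A call of potential $\Phi$ takes expected time $\gamma^{O(1)}(1+\Phi)$, including all recursive calls.*

*Proof.* We first bound the work done by a call that passes Line 1, without its recursive calls. It runs Eval at most $t$ times and otherwise spends time $\gamma^{O(1)}$. We include here the cost of its recursive calls that return in Line 1.

Let $d'=\min\{d,d^*\}$. The choice of $d^*$ gives $\ell_{d'}\le1+bMe$. Tolerances drop by a factor of at most $b$ per level. So by (3), each leaf of $W$ has budget at least $e'=\min\{w,\tau\ell_{d'}/\ell_d\}$. By the AM–GM inequality,
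$$\frac{\ell_{d'}}{\sqrt{e'}}\le\frac{\ell_{d'}}{\sqrt w}+\sqrt{\frac{\ell_{d'}\ell_d}{\tau}}\le\frac{2\ell_{d'}}{\sqrt w}+\frac{\sqrt w\,\ell_d}{\tau}\le\gamma^{O(1)}\Phi.$$
By Lemma 12, the call itself takes expected time $\gamma^{O(1)}\Phi$.

Next we bound the expected total potential of the calls made by one trial. Reveal $V_j$ only as far as needed. When the call with value $v$ is made, all that is known about $V_j$ is that $V_j\ge v$. If this call returns a witness, the trial therefore ends with conditional probability
$$\Pr[V_j=v\mid V_j\ge v]\ge v/(2\Gamma).$$
A trial ends at most once. Hence the values $v$ of its witness-returning calls have expected sum at most $2\Gamma$. Every call either has $v=1/b$ or directly follows a witness-returning call with value $v/2$. So the values $v$ of all its calls have expected sum at most $4\Gamma+3$.

A recursive call of nonzero potential has $\ell_{d-1}\ge\tau U_j$ and budget at most $w+ve$. Its potential is thus at most
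$$\frac{2\sqrt w\,\ell_d}{b\tau U_j}+\frac{ve}{\sqrt w}.$$
There are at most $3b$ indices $j$, and at most $1+\log b$ calls for each. Since $(1+\log b)^2\le\Gamma$, the expected total potential for one trial is at most
$$6(1+\log b)^2\,\frac{\sqrt w\,\ell_d}{\tau}+(4\Gamma+3)\frac e{\sqrt w}\le7\Gamma\Phi.$$

A call makes at most $tQ\le\Gamma$ trials. The expected total potential therefore grows by a factor of at most $7\Gamma^2$ per level. The lemma follows because $(h+1)(7\Gamma^2)^h\le\gamma^{O(1)}$. ∎

### 3.3 Main Theorem

*Proof of Theorem 1.* Choose $c$ large enough that $G_h\le\gamma^c$, and run $\mathrm{Test}(0,h,\{z\},k,K/G_h)$. Condition (3) holds because $w\le k\le K/G_h$. We answer Close if the call does, and Far otherwise.

Suppose that the conclusion of Lemma 13 holds. If the call returns Close, then $\mathrm{ED}(X,Y)\le K$ by (1). If it returns a witness with root $u$, then $z\notin Z_0(u)$. Lemma 10 gives $z\notin L_0(u)$, and so $\mathrm{ED}(X,Y)>k$ by (1). Either way the answer is correct.

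Since $\ell_h\le bn$, the potential of the call is at most
$$bG_h\cdot\frac{\sqrt w\,n}{K}+\frac k{\sqrt w}\le\gamma^{O(1)}\Big(\frac nK+\sqrt{\frac{nk}K}\Big).$$
Lemma 14 now bounds the expected running time. We stop the algorithm after ten times this bound, which adds at most $0.1$ to the error probability. Increasing $c$ if necessary completes the proof. ∎

*Proof of Corollary 2.* The algorithm of [BCFK24] solves the $(k,k\cdot2^{\Theta(\sqrt{\log k\log\log k})})$-gap problem in time $O(n/k+k^{2+o(1)})$. If $k^4\le n$, this is $O(n/k)$ and we are done.

Otherwise $\gamma(n)\le\gamma(k)^{O(1)}$. Let $K=\lceil k\gamma(n)^{2c}\rceil$. If $K\ge n$, answer Close. If not, Theorem 1 gives time $O(n/k+\sqrt n)$. ∎

*Proof of Corollary 3.* If $K/k\ge\gamma^c$, apply Theorem 1. Otherwise $k^\varepsilon<\gamma^c$, so $K=n^{o(1)}$. The exact algorithm of [LV88] then takes time $O(n+k^2)\le n^{1+o(1)}/K$. ∎

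## 4 Fast Approximate Pattern Matching

This section proves Lemma 8. We first cluster points in a product of graphs, and then use this recursively to cluster windows.

### 4.1 Clustering Tools

The following lemma combines Bourgain's random-subset embedding [Bou85], in its $\ell_\infty$ form [Mat96], with Indyk's separators [Ind01]. We include a proof because we need this particular offline version.

**Lemma 15 (Products of Graphs).** *Let $V$ be a set of $N\le n^{O(1)}$ points. Let $H_1,\dots,H_m$, where $m\le n$, be unweighted graphs of total size $L$, and let $\phi_j$ map $V$ to vertices of $H_j$. Define*
$$\delta(p,q)=\max_j\mathrm{dist}_{H_j}(\phi_j(p),\phi_j(q)).$$
*In time $(L+mN)\,t^{O(1)}$ we can compute subsets of $V$, called clusters, of total size $O(tN)$. Any two points with $\delta(p,q)\le3$ share a cluster. W.h.p., any two points that share a cluster satisfy $\delta(p,q)<t^4$.*

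*Proof.* **Embedding.** Let $\delta_j$ be the pseudometric on $V$ induced by $H_j$, capped at $t^4$. For each $j$ and each rate $2^{-1},\dots,2^{-(t+2)}$, sample $t$ subsets $A\subseteq V$ by including points independently at that rate. Each subset defines a *coordinate* $f(p)=\delta_j(p,A)$, where the distance to the empty set is $t^4$. One breadth-first search computes it, and $|f(p)-f(q)|\le\delta(p,q)$.

We claim that w.h.p., for all $p,q,j$, some coordinate differs on $p$ and $q$ by at least $\theta=\delta_j(p,q)/(2t+2)$. Assume $\theta>0$. Let $B_y\subseteq V$ be the closed $\delta_j$-ball of radius $y\theta$, centered at $p$ for even $y$ and at $q$ for odd $y$. As $N\le2^t$, some $y\in\{0,\dots,t\}$ satisfies $|B_{y+1}|\le2|B_y|$. These two balls are disjoint.

At the rate $2^{-i}$ with $2|B_y|\le2^i<4|B_y|$, a sample hits $B_y$ and misses $B_{y+1}$ with constant probability. Its coordinate then differs on $p$ and $q$ by at least $\theta$. We take $t$ samples at this rate, which proves the claim.

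**Clustering.** We process a set $R$, initially $V$, as follows. Suppose that some coordinate $f$ varies by more than $6t^2$ on $R$. The points within $3t^2$ of its maximum are then disjoint from those within $3t^2$ of its minimum. By symmetry, assume that the former make up at most half of $R$. Let
$$R_y=\{p\in R:f(p)\ge\max\nolimits_Rf-3y\}.$$
Since $(1+1/t)^{t^2}\ge2^t\ge N$, some integer $0\le y<t^2$ satisfies $|R_{y+1}|\le(1+1/t)|R_y|$. Process a copy of $R_{y+1}$ recursively, delete $R_y$ from $R$, and repeat. When no such coordinate remains, output $R$ as a cluster.

Consider two points with $\delta(p,q)\le3$. If one of them is deleted, both lie in the copy of $R_{y+1}$. Hence they end up in a common cluster. Within a cluster, the claim gives $\delta_j(p,q)\le6t^2(2t+2)<t^4$ for every $j$, so $\delta(p,q)<t^4$.

Set sizes at least halve in each recursive call, so the recursion depth is at most $t$. The total size of the sets grows by a factor of at most $1+1/t$ from one depth to the next. Thus all sets together have size $O(tN)$. For each coordinate, keep $R$ in a balanced search tree with subtree counts. An iteration then costs $m\,t^{O(1)}|R_{y+1}|$, which gives the time bound. ∎

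### 4.2 Algorithm

Let $\Delta=2^{\lceil\sqrt{\log n\log\log n}\rceil}$ and $g_d=\Delta t^{6(d+1)}$. In this section, $k$ is a local threshold.

An *instance* $(\mathcal B,\ell,k)$ consists of a set $\mathcal B$ of $n^{O(1)}$ integers and two powers of two, with $1\le\ell\le n^2$ and $k\le\ell$. We allow $k<1$. The *points* of the instance are the multiples of $\max\{1,k\}$ in the blocks $[y\ell,(y+1)\ell)$ for $y\in\mathcal B$. Their number $N$ satisfies
$$N\le\Psi:=|\mathcal B|\,\ell/\sqrt k.$$

**Lemma 16 (Clustering Windows).** *Given an instance, let $d=\lceil\log_\Delta\ell\rceil$. In expected time $\Delta^{O(1)}t^{O(d+1)}\Psi$ we can compute clusters of points, of total size $O(\Delta t^2N)$, such that w.h.p.:*

*(i) any two points with $D_{2\ell}(p,q)\le4k$ share a cluster;*

*(ii) any two points that share a cluster satisfy $D_\ell(p,q)\le g_dk$.*

*Proof.* **Base cases.** If $2\ell\le g_dk$, return a single cluster. If $k\le1/8$, then (i) only concerns equal windows. In this case we read the $5\ell$ characters around each block and group the points by their windows of radius $2\ell$. A suffix tree does this in time $Nt^{O(1)}$.

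**Recursive step.** Otherwise $k\ge1/4$, and $\ell'=\ell/\Delta$ exceeds $t^6k/2$. In particular, $\ell'$ is an integer and a multiple of $k$. Write $p_j=p+j\ell'$ for $|j|\le\Delta$.

Call an index *relevant* if it lies in $[(y-1)\Delta,(y+2)\Delta)$ for some $y\in\mathcal B$. There are at most $3\Delta|\mathcal B|$ relevant indices, and they include $\lfloor p_j/\ell'\rfloor$ for every point $p$ and every $j$. The *type* of a point $p$ is $\lfloor p/\ell'\rfloor\bmod3\Delta$.

We repeat the following steps $t$ times independently and return all clusters found. The variable $v$ ranges over the powers of two in $[1/\Delta,1]$.

1. For each residue $y$ modulo $3\Delta$, draw $u_y$ and $u'_y$ independently from these powers of two, with $\Pr[u_y\le v]=\Pr[u'_y\le v]=\sqrt{v/48}$ for $v<1$. Subscripts of $u$ and $u'$ are read modulo $3\Delta$.
2. For each $v$, let $\mathcal B_v$ consist of $y-1$, $y$ and $y+1$ for all relevant $y$ with $\min\{u_y,u'_y\}\le v$. Recursively cluster the instance $(\mathcal B_v,\ell',vk)$, unless it is empty.
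3. For each $v$, build a graph $H_v$ whose vertices are the points and clusters of this instance. Join each cluster to its members. Also join any two points that differ by at most $5k$.
4. For each ordered pair of types $(\alpha,\beta)$, let $U_j=\max\{u_{\alpha+j},u'_{\beta+j}\}$ for $|j|\le\Delta$. Apply Lemma 15 to the points of type $\alpha$ or $\beta$, with the graphs $H_{U_j}$ and the maps $p\mapsto p_j$.

Step 4 is well defined: if $p$ has type $\alpha$ or $\beta$, then the block of $p_j$ and both its neighbors belong to $\mathcal B_{U_j}$. Moreover, for a fixed pair $(\alpha,\beta)$, the $U_j$ are independent with distribution $\mathcal D(\Delta,48)$. This is because the $2\Delta+1$ values of $j$ are distinct modulo $3\Delta$.

We assume below that the recursive calls and the calls to Lemma 15 succeed.

**Property (i).** Let $p,q$ have types $\alpha,\beta$, and let $D_{2\ell}(p,q)\le4k$. Lemma 5(d) gives shifts $|s_j|\le4k$ with costs $c_j=D_{2\ell'}(p_j,q_j+s_j)$ of sum at most $48k$. By Lemma 7(a), with probability at least $1/2$ we have $\min\{1,c_j/(2k)\}\le U_j$ for all $j$. So w.h.p. this happens in one of the repetitions. Consider that repetition and fix $j$.

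If $U_j=1$, then $D_{2\ell'}(p_j,q_j)\le4k$ by Lemma 5(b). Hence $p_j$ and $q_j$ share a cluster and have distance at most $2$ in $H_1$.

If $U_j=v<1$, then $c_j\le2vk$. Round $q_j+s_j$ down to a multiple $q'$ of $\max\{1,vk\}$. This moves it by at most $vk$, so $D_{2\ell'}(p_j,q')\le4vk$ and $|q'-q_j|\le5k\le\ell'$. Thus $q'$ is a point of $H_v$, shares a cluster with $p_j$, and is equal or adjacent to $q_j$.

In both cases $p_j$ and $q_j$ have distance at most $3$ in $H_{U_j}$. By Lemma 15, $p$ and $q$ share a cluster.

**Property (ii).** For two points $p,q$, define
$$a_j=\frac{\min_{|s|\le5kt^4}D_{\ell'/2}(p_j,q_j+s)}{t^4g_{d-1}k}.$$
These numbers do not depend on the random choices. By Lemma 7(b) and a union bound, w.h.p. the following holds for all repetitions, pairs of types and pairs of points: if $a_j\le U_j$ for all $j$, then $\sum_ja_j<96t+3$.

Suppose that Step 4 puts $p$ and $q$ in one cluster. For each $j$, a path with fewer than $t^4$ edges joins $p_j$ to $q_j$ in $H_{U_j}$. View each passage through a cluster vertex as a jump. By induction, its $D_{\ell'}$-cost is at most $g_{d-1}kU_j$. View the other edges as slides. Their total length is at most $5kt^4\le\ell'/2$.

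Lemma 6 now gives $a_j\le U_j$ for every $j$. By Lemma 5(c),
$$D_\ell(p,q)\le(96t+3)t^4g_{d-1}k+30\Delta t^4k\le g_dk.$$

**Size and running time.** In each repetition, a point takes part in at most $6\Delta$ applications of Lemma 15. Hence the output has size $O(\Delta t^2N)$.

Each recursive instance has at most $9\Delta N$ points, and each of these is adjacent in $H_v$ to $O(\Delta)$ other points. So the work outside the recursive calls is $(\Delta t)^{O(1)}N\le(\Delta t)^{O(1)}\Psi$.

Finally, $\mathbb E|\mathcal B_v|\le9\Delta|\mathcal B|\cdot2\sqrt v$. The value of $\Psi$ for the recursive instance therefore has expectation
$$\mathbb E\Big[\frac{|\mathcal B_v|\,\ell'}{\sqrt{vk}}\Big]\le18\Psi.$$
There are at most $t(1+\log\Delta)\le t^2$ recursive instances, and the recursion has depth at most $d$. Summing over the levels proves the time bound. The total number of calls is $t^{O(d+1)}=n^{o(1)}$, so the union bounds cover the whole recursion. ∎

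### 4.3 From Clusters to Occurrences

*Proof of Lemma 8.* If $E<1$, use exact pattern matching in time $O(|T|)$ [KMP77]. Otherwise, let $k$ be the power of two in $[E,2E)$, let $m=|P|$, and let $S$ be the periodic extension of $PT$.

Consider all pairs $(o,\ell)$ such that $\ell\ge k$ is a power of two,
$$o\in\{2\ell,\ 3\ell,\ m-2\ell,\ m-3\ell\}\qquad\text{and}\qquad2\ell\le o\le m-2\ell.$$
There are $O(t)$ such pairs. Their intervals $[o-\ell,o+\ell)$ cover all positions of $P$ except possibly the first and last $2k$. Indeed, for $2k\le y\le m/2$, choose $\ell$ with $2\ell\le y<4\ell$ and let $o=\ell\lfloor y/\ell\rfloor$. Then $o+2\ell\le2y\le m$. The right half is symmetric.

For each pair, apply Lemma 16 to the length-$\ell$ blocks that meet $[0,m+|T|]$, with threshold $k$. Write $\langle y\rangle$ for the multiple of $k$ nearest to $y$, rounding ties down. We put $i$ into $A$ if, for every pair $(o,\ell)$, the points $\langle o\rangle$ and $\langle m+i+o\rangle$ share a cluster. Rounding both positions changes a window distance by at most $2k$.

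If $\mathrm{ED}(P,T[i..i+m))\le E$, then heredity gives $D_{2\ell}(o,m+i+o)\le k$ for every pair. The rounded points have distance at most $3k$, so $i\in A$.

Conversely, let $i\in A$ and $d=\lceil\log_\Delta n^2\rceil$. Then $D_\ell(o,m+i+o)\le(g_d+2)k$ for every pair. By heredity and subadditivity,
$$\mathrm{ED}(P,T[i..i+m))\le4k+O(t)\cdot(g_d+2)k\le gE$$
for $g=t^2g_d=2^{O(\sqrt{\log n\log\log n})}$.

Each call to Lemma 16 has $\Psi=O(|T|/\sqrt E)$. A scan of its output finds all points that share a cluster with $\langle o\rangle$, and each such point corresponds to an interval of values $i$. Intersecting these $O(t)$ lists of intervals yields $A$ within the claimed time. ∎

## 5 Lower Bound

We use random rotations of blocks, following the approach of [BEK+03, AN10], and choose their number and size to fit $k$ and $K$.

*Proof of Theorem 4.* Let $L=K+1$, $N=\lfloor n/L\rfloor$ and $R=\lceil k/(2N)\rceil\le L$. Both strings consist of $N$ blocks of length $L$, followed by a fixed common suffix.

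In the distribution $\mathcal Y$, the blocks $X_j$ are independent and uniformly random. The block $Y_j$ is the cyclic rotation of $X_j$ by an independent uniform amount $s_j\in\{0,\dots,R-1\}$. Then $\mathrm{ED}(X,Y)\le2N(R-1)\le k$.

Suppose that an algorithm makes at most $q$ queries. Fix an index $j$ such that, under $\mathcal Y$, the expected number of queries to $X_j$ and $Y_j$ is at most $q/N$. The distribution $\mathcal N$ is obtained from $\mathcal Y$ by replacing $Y_j$ with an independent uniformly random block. With probability at least $0.99$, none of the characters of this block occurs in $X$. In that case $\mathrm{ED}(X,Y)\ge L>K$.

Modify the algorithm to answer Far as soon as it would exceed $q'=100q/N$ queries to $X_j$ and $Y_j$. By Markov's inequality, it still answers Close with probability at least $2/3-0.01$ under $\mathcal Y$. Under $\mathcal N$, it does so with probability at most $1/3+0.01$.

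Say that a *collision* occurs if the algorithm queries both a position of $X_j$ and the position of $Y_j$ to which the rotation by $s_j$ sends it. Until a collision occurs, the answers have the same distribution under $\mathcal Y$ and $\mathcal N$. Under $\mathcal N$, the queries are independent of $s_j$, and each pair of positions collides for at most one value of $s_j$. So a collision has probability at most $q'^2/R$.

It follows that $q'^2/R\ge0.3$. Therefore
$$q=\Omega(N\sqrt R)=\Omega(N+\sqrt{Nk})=\Omega\Big(\frac nK+\sqrt{\frac{nk}K}\Big).\qquad∎$$
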